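\documentclass[reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HL}{\mathcal{M}}
\newcommand{\les}{\lesssim}
\newcommand{\pa}{\partial}
\newcommand{\tg}{\tilde g}
\newcommand{\trho}{\tilde\rho}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Nonradial blowup for the 4D NLS with combined terms]{On nonradial finite time blowup for the 4D nonlinear Schr\"odinger equation with combined terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing energy-critical Schr\"odinger equation on $\R^4$, with or without a defocusing subcritical term. We prove that every nonzero $H^1$ solution with nonpositive energy blows up in finite time, with no assumption of symmetry or finite variance, and that its lifespan is at most a constant times its mass. The same holds in the blowup region of Miao, Zhao and Zheng up to a fixed positive energy. Up to the ground state energy, their radial assumption can be replaced by invariance under a single circle action. Moreover, at no energy can the $\dot H^1$ norm of a global solution tend to infinity. The proofs use a virial multiplier built from the Newtonian potential of the mass density.
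\end{abstract}
\maketitle

\section{Introduction}

We consider the Cauchy problem
\begin{equation}\label{CNLS}
\left\{\begin{aligned}
i\pa_tu+\Delta u&=-|u|^2u+\nu|u|^pu,\quad (t,x)\in\R\times\R^4,\\
u(0)&=u_0\in H^1(\R^4),
\end{aligned}\right.\tag{CNLS}
\end{equation}
where $\nu\ge0$ and $0<p<2$. Its solutions conserve the mass and the energy
\[
M(u)=\int|u|^2dx,\qquad
E(u)=\int\Big[\frac12|\nabla u|^2-\frac14|u|^4+\frac{\nu}{p+2}|u|^{p+2}\Big]dx .
\]
The choice $\nu=0$ gives the focusing energy-critical NLS, and $(\nu,p)=(1,\frac43)$ gives the equation of Miao, Zhao and Zheng \cite{MZZ}. Let $W=(1+|x|^2/8)^{-1}$ be the ground state, put $m=\frac14\|\nabla W\|_2^2$, and define
\[
\K^\pm=\big\{f\in H^1(\R^4):\ E(f)<m,\ \ \pm(4m-\|\nabla f\|_2^2)>0\big\}.
\]
For $(\nu,p)=(1,\frac43)$ these are the regions of \cite{MZZ}; see Section 2.2.

The dichotomy below the ground state goes back to Kenig and Merle \cite{KM}. Dodson \cite{Dodson} proved nonradial scattering for $\nu=0$ in dimension four, and Miao, Xu and Zhao \cite{MXZ} treated the radial problem with combined terms in dimension three. The main theorem of \cite{MZZ} states that all data in $\K^+$ scatter and that \emph{radial} data in $\K^-$ blow up in finite time. For the dynamics at the threshold of a related equation, see \cite{AMMZ}.

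The classical blowup arguments need finite variance (Glassey \cite{Glassey}) or radial symmetry (Ogawa and Tsutsumi \cite{OT}). For general data, Holmer and Roudenko \cite{HR} and Du, Wu and Zhang \cite{DWZ} obtained only an alternative between blowup in finite time and growth of a Sobolev norm in infinite time. Recently Yang \cite{Yang} removed both assumptions for the cubic NLS on $\R^3$. Liu and Yang \cite{LY} extended this to pure powers with critical regularity $0<s_c\le\frac12$. Their multiplier is built from one-dimensional marginals of the mass, and the estimate on slices that it requires fails for $s_c>\frac12$ \cite[Remark 3.3]{LY}.

Here $s_c=1$. In the energy-critical case, Ma, Miao, Yang, Zhang and Zheng \cite{MMYZZ} prove finite time blowup for radial $\dot H^1$ data. For general data in dimensions five and higher, they bound $\limsup\|\nabla u(t)\|_2$ from below. To our knowledge, finite time blowup of general $H^1$ solutions has been open in the energy-critical case, even for negative energy.

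Our main result is the following.

\begin{thm}\label{thm:main}
There are absolute constants $E_0\in(0,m)$ and $C>0$ with the following property. Let $u_0\in\K^-$, and let $I$ be the maximal lifespan of the solution to \eqref{CNLS}.
\begin{enumerate}
\item If $E(u_0)\le E_0$, then
\[
|I|\le\frac{C\,M(u_0)}{\sqrt{1+|E(u_0)|}} .
\]
In particular, every nonzero $u_0\in H^1(\R^4)$ with $E(u_0)\le0$ blows up in finite time in both directions.
\item Let $\mathfrak G\subset O(4)$ be a subgroup all of whose orbits on $S^3$ are infinite. If $u_0\circ A$ is a constant multiple of $u_0$ for each $A\in\mathfrak G$, then $|I|<\infty$.
\end{enumerate}
\end{thm}

For $\mathfrak G=O(4)$, part (2) is the blowup statement of \cite{MZZ}. One may also take the circle $z\mapsto e^{i\vartheta}z$ acting on $\R^4=\mathbb C^2$. Part (1) follows from an estimate that holds at every energy. Put $\Phi(y)=\min\{y,y^{1/5}\}$.

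\begin{thm}\label{thm:apriori}
There are absolute constants $c_0,C_0>0$ such that every solution to \eqref{CNLS} on an open interval $I$ satisfies
\begin{equation}\label{apriori}
\int_I\zeta^2\Big[c_0\,\Phi\big(\|\nabla u(t)\|_2^2\big)-E(u)\Big]dt\le C_0\,M(u)^2\int_I|\zeta'|^2dt
\end{equation}
for all real Lipschitz functions $\zeta$ with compact support in $I$. In particular, if $[0,\infty)\subset I$, then
\[
\limsup_{T\to\infty}\frac1T\int_0^T\Phi\big(\|\nabla u(t)\|_2^2\big)dt\le\frac{E(u)}{c_0},
\]
so $\|\nabla u(t)\|_2$ does not tend to infinity as $t\to\infty$.
\end{thm}

Part (2) of Theorem \ref{thm:main} follows from a criterion that involves no symmetry.

\begin{prop}\label{prop:tight}
Let $u$ solve \eqref{CNLS} on an interval $J$, with values in $\K^-$. Suppose that, for every $N>0$,
\begin{equation}\label{tight}
\lim_{R\to\infty}\ \sup\big\{\|u(t)\|_{L^4(|x|>R)}:\ t\in J,\ \|\nabla u(t)\|_2\le N\big\}=0,
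\end{equation}
where $\sup\emptyset=0$. Then $J$ is bounded.
\end{prop}

\begin{rem}
We expect all data in $\K^-$ to blow up in finite time, but we do not prove this. The constant $E_0$ is small, and the range $E_0<E<m$ without symmetry remains open. By Proposition \ref{prop:tight}, a global solution in that range would have to carry a fixed amount of $L^4$ norm to spatial infinity along times at which its $H^1$ norm is bounded.
\end{rem}

We now describe the proof. Suppose that a vector field $X$ satisfies $\nabla X\le\Id$ everywhere and $\dv X=2$ wherever $|u|^4$ matters. Then the main terms in the derivative of $2\int X\cdot\mathrm{Im}(\bar u\nabla u)$ add up to at most $8E(u)$. In $\R^4$, every superharmonic potential $0\le h\le1$ yields a field with $\nabla X\le h\,\Id$ and $\dv X=2h$. We therefore look for such an $h$ that is close to $1$ where $u$ concentrates.

If $h$ is a concave increasing function of the Newtonian potential $g$ of $|u|^2$, then $h$ is superharmonic and the term containing $\pa_tX$ has a good sign. However, the value $\dv X=2$ leaves no room for errors of size $\varepsilon\|\nabla u\|_2^2$. Every error must be absorbed by the nonnegative matrix $\Id-\nabla X$, which can be very degenerate. To achieve this we split $g$ into a slowly varying background and a local part, and let $h$ depend on the two in different ways.

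Three features of the argument appear in \cite{Yang}: a multiplier that depends monotonically on the mass, a logarithmically slow transition, and a final Riccati inequality. Our stopping radius is a variant of Shen's auxiliary function \cite{Shen}, and Lemma \ref{lem:hed} uses Hedberg's argument \cite{Hedberg}.

The paper is organized as follows. Section 2 collects the tools and the variational facts. Section 3 constructs the multiplier, and Section 4 proves the virial estimate. Section 5 proves the three results above.

\section{Basic estimates and variational method}

\subsection{Basic tools}
For a ball $B$ we write $f(B)=\int_Bf$ and $\av f_B=f(B)/|B|$. The maximal operator is $\HL$, and $\HL_qf=(\HL|f|^q)^{1/q}$. We put $\Gamma(z)=(4\pi^2|z|^2)^{-1}$, so that $-\Delta(\Gamma*f)=f$. We fix smooth radial functions $\varphi$ and $\phi$ such that
\[
\one_{B(0,1)}\le\varphi\le\one_{B(0,2)},\qquad \phi\ge0,\quad\operatorname{supp}\phi\subset B(0,1),\quad\int\phi=1 .
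\]
For $a>0$ let $\phi_a=a^{-4}\phi(\cdot/a)$, and let $\phi_0$ be the Dirac mass.

We use the following standard facts; see \cite{Grafakos,Peetre}.
\begin{itemize}
\item (John--Nirenberg) $\av{\exp(c|f-\av f_B|/\|f\|_{BMO})}_B\le C$ for all balls $B$.
\item (Muckenhoupt) If $\av w_B\av{w^{-3}}_B^{1/3}\le C$ for all balls, then $\HL$ is bounded on $L^{4/3}(w)$, with norm controlled by $C$. Equivalently, $\HL_{3/2}$ is bounded on $L^2(w)$.
\item (Lorentz spaces) $\HL$ and $\HL_{3/2}$ are bounded on $L^{2,1}(\R^4)$. Moreover $\int|f_1f_2|\les\|f_1\|_{L^{2,1}}\|f_2\|_{L^{2,\infty}}$ and $\||f|^2\|_{L^{2,1}}\les\|\nabla f\|_2^2$.
\end{itemize}

\begin{lem}\label{lem:hed}
Let $f\in H^1(\R^4)$, $x\in\R^4$ and $r\ge0$. If $\int_{B(x,s)}|f|^2\le as^2$ for all $s>r$, then
\[
\sup_{s>r}\av{|f|^2}_{B(x,s)}^2\les a\,\mathcal N^2,\qquad\text{where }\ \mathcal N=\sup_{s>r}\av{|\nabla f|^{4/3}}_{B(x,s)}^{3/4}.
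\]
In particular,
\begin{equation}\label{refined}
\|f\|_4^4\les\|\nabla f\|_2^2\,\sup_{x,s}s^{-2}\int_{B(x,s)}|f|^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $s>r$. For $s'\ge s$, apply the Sobolev--Poincar\'e inequality on a dyadic chain of balls from $B(x,s)$ to $B(x,s')$. This gives
\[
\av{|f|^2}_{B(x,s)}^{1/2}\les s'\mathcal N+a^{1/2}/s'.
\]
For $0<s'<s$ the same bound follows from the hypothesis. Now optimize in $s'$. To get \eqref{refined}, take $r=0$ and integrate in $x$.
\end{proof}

By the local theory \cite{TVZ}, \eqref{CNLS} has a unique maximal solution $u\in C(I;H^1)$ with $\nabla u\in L^2_{t,\rm loc}L^4_x$, and $M$ and $E$ are conserved. Let $v=\kappa^{-1/2}u$ for a constant $\kappa>0$, and put
\[
\rho=|v|^2,\qquad j=2\,\mathrm{Im}(\bar v\nabla v).
\]
Mollifying the equation gives, in the sense of distributions,
\begin{align}
\pa_t\rho&=-\dv j,\label{mass}\\
\pa_tj&=-4\dv\mathrm{Re}(\nabla v\otimes\nabla\bar v)+\nabla\Delta\rho
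+\kappa^{-1}\nabla\Big(|u|^4-\frac{2p\nu}{p+2}|u|^{p+2}\Big).\label{mom}
\end{align}
Here $\rho\in C(I;L^1\cap L^2)$ and $j,\nabla\rho\in C(I;L^1\cap L^{4/3})$. In particular, \eqref{mass} can be tested against bounded Lipschitz functions.

\subsection{Variational estimates}
The sharp Sobolev inequality \cite{Talenti} reads
\begin{equation}\label{sob}
4m\,\|f\|_4^4\le\|\nabla f\|_2^4 .
\end{equation}

\begin{lem}\label{lem:var}
The set $\K^-$ is invariant under the flow, and it contains every nonzero $f\in H^1$ with $E(f)\le0$. Every $f\in\K^-$ satisfies $\|f\|_4^4>4m$.
\end{lem}

\begin{proof}
With $y=\|\nabla f\|_2^2$, \eqref{sob} gives $E(f)\ge y/2-y^2/(16m)$. Thus $E(f)<m$ excludes $y=4m$, and invariance follows by continuity. If $E(f)\le0$ and $f\ne0$, then $y\ge8m$. Finally, $\|f\|_4^4\ge2y-4E(f)>4m$ on $\K^-$.
\end{proof}

For $(\nu,p)=(1,\frac43)$, the two regions of $\{E<m\}$ are defined in \cite{MZZ} by the sign of $K(f)=\|\nabla f\|_2^2-\|f\|_4^4+\frac45\|f\|_{10/3}^{10/3}$. If $K(f)<0$, then $\|\nabla f\|_2^2>4m$ by \eqref{sob}. If $K(f)\ge0$, then $\|\nabla f\|_2^2\le4E(f)<4m$. So the two definitions agree.

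\begin{lem}\label{lem:sym}
Let $\mathfrak G$ be as in Theorem \ref{thm:main}, and let $N>0$. Then $\|f\|_{L^4(|x|>R)}\to0$ as $R\to\infty$, uniformly over all $f$ such that $\|f\|_{H^1}\le N$ and $|f|$ is $\mathfrak G$-invariant.
\end{lem}

\begin{proof}
Suppose that $\|f\|_{L^4(|x|>2R)}\ge\varepsilon$ with $R\ge1$. Apply \eqref{refined} to $(1-\varphi(\cdot/R))f$. We obtain a ball $B=B(x,s)$ that meets $\{|y|\ge R\}$ and satisfies $\int_B|f|^2\ge cs^2$, where $c=c(\varepsilon,N)>0$. Hence $s\le Nc^{-1/2}$ and $\int_B|f|^4\gtrsim c^2$.

Since $S^3$ is compact, for each $n$ there is $\varepsilon_n>0$ such that every orbit in $S^3$ contains $n$ points at mutual distance at least $\varepsilon_n$. So $B$ has $n$ disjoint images under $\mathfrak G$ once $R$ is large in terms of $n,\varepsilon,N$. For large $n$ this contradicts $\|f\|_4\les N$.
\end{proof}

\section{Construction of the multiplier}

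Throughout Sections 3 and 4, $\eta>0$ is any sufficiently small number, and
\[
\sigma=\eta^4,\qquad\kappa=e^{-1/\eta^2},\qquad\lambda=\eta+\kappa,\qquad\delta=\lambda^2\sigma^2 .
\]
We define $v,\rho,j$ with this $\kappa$. Implicit constants are absolute, unless we write $\les_\eta$. We usually omit the time variable.

We also fix a time-independent background density $\rho_0$, in one of two ways. Either $\rho_0=0$, in which case we set $R=\infty$, or
\begin{equation}\label{rho0}
\rho_0=\sigma|x|^{-2}\one_{\{R<|x|<LR\}},\qquad L=\eta^{-2/(\lambda\sigma)},\qquad R^2\ge2\|\rho\|_1/\sigma .
\end{equation}
The second choice is needed only for Proposition \ref{prop:tight}. In both cases
\[
\rho_0(B(x,s))\les\sigma s^2,\qquad\rho_0\le\sigma R^{-2},\qquad\|\rho_0\|_{L^{2,1}}\les_\eta1 .
\]

\subsection{The stopping radius}
Put $\chi(a)=\min\{1,(2a/\sigma-1)_+\}$ and
\[
\theta(x,s)=s^{-2}\int\varphi\Big(\frac{y-x}s\Big)\rho(y)\,dy,\qquad
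\ell(x)=\sup_{s>0}s\,\chi(\theta(x,s)).
\]
Then $\ell\le R$. If $s>\ell(x)$, then $\theta(x,s)<\sigma$. Hence
\begin{equation}\label{above}
\rho(B(x,s))\le\sigma s^2\qquad\text{for }s\ge\ell(x).
\end{equation}
We call the pair $(x,s)$ \emph{active} if $s\ge\ell(x)$ and $\theta(x,s)\ge\sigma/2$.

\begin{lem}\label{lem:ell}
The function $\ell$ is Lipschitz on $J\times\R^4$ for each compact interval $J\subset I$, and $|\nabla\ell|\le C_1$ for an absolute constant $C_1\ge1$. If $\ell(x)>0$, the supremum is attained at some $s$ for which $(x,s)$ is active. For almost every such $(t,x)$,
\begin{equation}\label{elldot}
|\pa_t\ell(x)|^2\les\frac1{\sigma s^2}\int_{B(x,2s)}|\nabla v|^2 .
\end{equation}
\end{lem}

\begin{proof}
We have $\theta\le s^{-2}\|\rho\|_1$ and $\theta\les\|\rho\|_{L^2(B(x,2s))}$, and $\rho(J)$ is compact in $L^2$. So only $s$ in a compact subset of $(0,\infty)$ contribute to the supremum. For these $s$, by \eqref{mass}, $\theta$ is $C^1$ in $(t,x)$ with bounded derivatives. Thus $\ell$ is Lipschitz and the supremum is attained. If $\ell(x)>0$, a maximizer is clearly active.

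At a point where $\ell>0$ is differentiable, compare $\ell$ with $s\chi(\theta(\cdot,s))$ for the maximizing $s$. This gives $|\pa\ell|\le2s\sigma^{-1}|\pa\theta|$ for each derivative $\pa$ in $(t,x)$. By \eqref{above},
\[
|\nabla\theta|\les\sigma/s,\qquad
|\pa_t\theta|\les s^{-3}\int_{B(x,2s)}|j|\les\sigma^{1/2}s^{-2}\|\nabla v\|_{L^2(B(x,2s))}.
\]
On $\{\ell=0\}$ the derivatives of $\ell$ vanish almost everywhere. The lemma follows.
\end{proof}

Set $r=\ell/(100C_1)$. This function is $\frac1{100}$-Lipschitz in $x$, and
\begin{equation}\label{above2}
\rho(B(x,s))\les\sigma s^2\qquad\text{for }s\ge r(x).
\end{equation}
Also $r\sim r(x)$ on $B(x,10r(x))$. By Fubini's theorem, for $f\ge0$ and $1\le A\le10$,
\begin{equation}\label{fub}
\int_{\{r>0\}}f\,dx\sim\int_{\{r>0\}}\av f_{B(x,Ar(x))}\,dx .
\end{equation}

\subsection{The potentials}
We spread the mass at $y$ over the scale $r(y)$. Define
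\[
\trho=\rho_0+\int\phi_{r(y)}(\cdot-y)\rho(y)\,dy,\qquad
g=\Gamma*(\rho+\rho_0),\qquad\tg=\Gamma*\trho,\qquad b=g-\tg .
\]
Then
\begin{equation}\label{b}
b(x)=\int\Lambda_{r(y)}(x-y)\rho(y)\,dy,\qquad\Lambda_a=\Gamma-\Gamma*\phi_a .
\end{equation}
By Newton's theorem and scaling,
\begin{equation}\label{Lam}
0\le\Lambda_a\le\Gamma\one_{|z|\le a},\qquad\Gamma-\Lambda_a\les a^{-2},\qquad
|\nabla\Lambda_a|+|\pa_a\Lambda_a|\les|z|^{-3}\one_{|z|\le a}.
\end{equation}
In particular $b\ge0$, and $b=0$ on $\{r=0\}$. Finally, put
\[
w=e^{-\lambda\tg},\qquad V(x)=\sup_{s>r(x)}\av\rho_{B(x,s)},\qquad V_+=V+\HL\rho_0 .
\]

\begin{lem}\label{lem:pot}
The following statements hold.
\begin{enumerate}
\item $\trho(B(x,s))\les\min\{\sigma s^2,V_+(x)s^4\}$ for all $x$ and $s$. Moreover, $\trho\les V_+$ and $|\nabla\tg|^2\les\sigma V_+$.
\item If $s\ge r(x)$, then $\av{b^{3/2}}_{B(x,s)}\les\sigma^{3/2}$.
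\item For every ball $B$,
\[
\av{\tg-\inf\nolimits_B\tg}_B\les\sigma,\qquad\av{w^{-3}}_B\les(\sup\nolimits_Bw)^{-3},\qquad\sup\nolimits_{2B}w\les\sup\nolimits_Bw .
\]
Also $w\sim w(x)$ on $B(x,10r(x))$.
\end{enumerate}
\end{lem}

\begin{proof}
If $s\ge r(x)$ and $B(y,r(y))$ meets $B(x,s)$, then $|y-x|\le3s$. For such $s$ we get $(\trho-\rho_0)(B(x,s))\le\rho(B(x,3s))$. On $B(x,r(x))$ we have $\trho-\rho_0\les r(x)^{-4}\rho(B(x,3r(x)))$. Together with \eqref{above2}, these give the first bound in (1). The second follows by Lebesgue differentiation, and the third from
\[
|\nabla\tg(x)|\les\int_0^\infty s^{-4}\trho(B(x,s))\,ds\les\int_0^\infty\min\{\sigma s^{-2},V_+(x)\}\,ds .
\]

For (2), note that $b\le\Gamma*(\rho\one_{B(x,3s)})$ on $B(x,s)$. Now use Minkowski's inequality and \eqref{above2}.

For (3), use the bound $\trho(B(x,s))\les\sigma s^2$. It shows that $\Gamma*(\trho\one_{2B})\ge0$ has mean $O(\sigma)$ on $B$, and that the rest of $\tg$ has oscillation $O(\sigma)$ on $B$. This proves the first bound. Since $\lambda\sigma$ is small, the John--Nirenberg inequality gives the second. The third follows from the second, applied to $2B$. Finally, $r\le R$ gives $V_+\les\sigma r^{-2}$, so $|\nabla\tg|\les\sigma/r$ on $\{r>0\}$.
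\end{proof}

In particular, $\rho$ and $\trho$ lie in $L^1\cap L^2$. So $g,\tg\in L^3$, their gradients lie in $L^2\cap L^4$, and their Hessians lie in $L^2$. These bounds are locally uniform in time.

\subsection{The multiplier}
Define
\[
G=\lambda\tg+\kappa b+\eta\log(1+b),\qquad k=e^{-G}=w\,(1+b)^{-\eta}e^{-\kappa b},\qquad h=1-k .
\]
Regarded as a function of $(g,\tg)$, $G$ has the partial derivatives
\[
G_1=\kappa+\frac\eta{1+b},\qquad G_2=\frac{\eta b}{1+b},\qquad\text{with }G_1+G_2=\lambda .
\]
With $Y=\nabla b/(1+b)$, we compute
\begin{equation}\label{mu}
\mu:=-\Delta h=k\big(|\nabla G|^2+G_1(\rho+\rho_0)+G_2\trho+\eta|Y|^2\big)\ge0 .
\end{equation}
Thus $\mu\in L^1\cap L^2$, and $0\le h\le\min\{1,\lambda g\}$. The function $h-\Gamma*\mu$ is harmonic and lies in $L^3$, so $h=\Gamma*\mu$. Averaging the inequality $\Gamma*\mu\le\lambda g$ over large spheres gives
\begin{equation}\label{mumass}
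\|\mu\|_1\le\lambda\|\rho+\rho_0\|_1 .
\end{equation}

Our multiplier is
\[
X(x)=-2\nabla\Gamma*h(x)=\frac1{4\pi^2}\int\frac{x-y}{|x-y|^2}\,\mu(y)\,dy .
\]
By the Cauchy--Schwarz inequality, $|X|^2\les\|\mu\|_1$. Differentiating, we find
\begin{equation}\label{dX}
\nabla X=h\,\Id-2Q,\qquad Q(x)=\frac1{4\pi^2}\int\frac{(x-y)\otimes(x-y)}{|x-y|^4}\,\mu(y)\,dy .
\end{equation}
Here $Q\ge0$ and $\operatorname{tr}Q=h$. So $X$ is Lipschitz and $\dv X=2h$. All errors will be absorbed by the quantity
\[
\G=\int(\Id-\nabla X)(\nabla v,\nabla\bar v)=\int\big[k|\nabla v|^2+2Q(\nabla v,\nabla\bar v)\big].
\]

The next lemma shows that $Q$ is nondegenerate near active pairs. Let $\mathcal S(y)$ be the set of $s\in2^{\mathbb Z}$ for which there is an active pair $(x,s')$ with $s/2<s'\le s$ and $|x-y|\le2s$.

\begin{lem}\label{lem:Q}
For every $y$, we have $\displaystyle Q(y)\gtrsim\delta\sum_{s\in\mathcal S(y)}\big(\sup\nolimits_{B(y,2s)}w\big)\,\Id$.
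\end{lem}

\begin{proof}
Let $(x,s')$ be active and let $B=B(x,2s')$. We have
\[
|G-\lambda g|=\eta\big(b-\log(1+b)\big)\le\eta b^{3/2}.
\]
With $\psi=\varphi((\cdot-x)/s')$, Lemma \ref{lem:pot}(2) then gives
\[
\int\nabla G\cdot\nabla\psi=\lambda\int\psi\,(\rho+\rho_0)+O(\eta\sigma^{3/2}s'^2)\ge\tfrac14\lambda\sigma s'^2 .
\]
Hence $\av{|\nabla G|}_B\gtrsim\lambda\sigma/s'$.

On the other hand, $|\nabla G|\le\lambda(|\nabla g|+|\nabla\tg|)$. Both $\rho+\rho_0$ and $\trho$ give mass $O(\sigma a^2)$ to $B(x,a)$ for all $a\ge s'$. Apply Minkowski's inequality to the mass in $2B$, and estimate the contribution of the rest pointwise. This gives $\av{|\nabla G|^{5/4}}_B^{4/5}\les\lambda\sigma/s'$. By H\"older's inequality, $|\nabla G|\gtrsim\lambda\sigma/s'$ on a subset of $B$ of measure at least $c|B|$, with $c$ absolute.

Fix $y$ and a unit vector $\xi$. Remove from this subset the sets $\{b>1\}$ and $\{\tg>\inf_B\tg+1\}$, which have relative measure $O(\sigma)$ by Lemma \ref{lem:pot}. Remove also the slab $\{z:|(z-y)\cdot\xi|\le c's'\}$, with $c'$ small. What remains has measure at least $c|B|/2$, and on it
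\[
\mu\ge k|\nabla G|^2\gtrsim\delta s'^{-2}\sup\nolimits_Bw .
\]
By the doubling property in Lemma \ref{lem:pot}(3), for each $s\in\mathcal S(y)$ we obtain
\[
s^{-4}\int_{B(y,4s)}|(z-y)\cdot\xi|^2\mu(z)\,dz\gtrsim\delta\sup\nolimits_{B(y,2s)}w .
\]
The sum of the left side over all $s\in2^{\mathbb Z}$ is $O(Q(y)(\xi,\xi))$.
\end{proof}

Put
\[
\omega=k+\delta w,\qquad\D=\G+R^{-2}\|\rho\|_1 .
\]
If $r(y)>0$, then $\mathcal S(y)$ is nonempty. If $r(y)=0$, then $k(y)=w(y)$. In both cases $k\,\Id+2Q\gtrsim\omega\,\Id$ at $y$. Therefore
\begin{equation}\label{gain}
\int\omega|\nabla v|^2\les\G .
\end{equation}

\section{The virial estimate}

\subsection{The spatial errors}

\begin{lem}\label{lem:V}
We have $\int wV_+\rho\les\sigma\D$.
\end{lem}

\begin{proof}
The term $\HL\rho_0$ contributes at most $\sigma R^{-2}\|\rho\|_1$. On $\{r=0\}$ we have $\rho\le V$ almost everywhere. If $r(x)>0$, then $wV\les w(x)V(x)$ on $B(x,r(x))$, and the mean of $\rho$ over this ball is at most $V(x)$. So \eqref{fub} gives $\int wV\rho\les\int wV^2$.

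Let $Z=\{1+b>e^{1/\eta}\}$. Outside $Z$ we have $k\ge e^{-2}w$. By Lemma \ref{lem:pot}(2), $Z$ has relative measure $O(e^{-1/\eta})$ in $B(x,s)$ whenever $s\ge r(x)$. Lemma \ref{lem:hed}, \eqref{above2} and H\"older's inequality now give
\[
V^2\les\sigma\big[\HL_{3/2}(\one_{Z^c}\nabla v)+e^{-1/(12\eta)}\HL_{3/2}(\nabla v)\big]^2 .
\]
By Lemma \ref{lem:pot}(3), Muckenhoupt's theorem applies to $w$. Since $e^{-1/(6\eta)}\le\delta$, we conclude from \eqref{gain} that
\[
\int wV^2\les\sigma\int w(\one_{Z^c}+\delta)|\nabla v|^2\les\sigma\G .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:space}
We have $\big|\int\nabla h\cdot\nabla\rho\big|+\kappa\int k\rho^2\les\eta\D$.
\end{lem}

\begin{proof}
We first claim that
\begin{equation}\label{tail}
\kappa(1+b)k\le\eta\,\omega .
\end{equation}
This is clear if $\kappa(1+b)\le\eta$. Otherwise we use $\kappa(1+b)e^{-\kappa b}\le1$. The left side is then at most $w(\kappa/\eta)^\eta\le2e^{-1/\eta}w\le\eta\delta w$.

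Since $\nabla G=\lambda\nabla\tg+(\eta+\kappa(1+b))Y$, \eqref{tail} gives
\begin{equation}\label{gradk}
\max\{|\nabla k|,|\nabla\omega|\}\le\omega\big(\lambda|\nabla\tg|+2\eta|Y|\big).
\end{equation}
Since $\omega\le2w$, Lemmas \ref{lem:pot}(1) and \ref{lem:V} give
\begin{equation}\label{bg}
\int\omega\rho\,\trho\les\sigma\D,\qquad\int\omega\rho|\nabla\tg|^2\les\sigma^2\D .
\end{equation}

Next, $\Delta b=\trho-\rho-\rho_0$ implies
\[
|Y|^2+\frac\rho{1+b}\le\trho-\dv Y .
\]
We multiply by $\omega\rho\in L^2\cap W^{1,4/3}$ and integrate by parts, which is allowed because $Y\in L^4$ and $\dv Y\in L^2$. The finite quantity $\mathcal H=\int\omega\rho\,(|Y|^2+\frac\rho{1+b})$ thus satisfies
\[
\mathcal H\le\int\omega\rho\,\trho+2\int\omega|Y||v||\nabla v|+\int\omega\rho|Y|\big(\lambda|\nabla\tg|+2\eta|Y|\big).
\]
By the Cauchy--Schwarz inequality, \eqref{gain} and \eqref{bg}, we get $\mathcal H\les\D$. Now \eqref{tail} gives $\kappa\int k\rho^2\le\eta\mathcal H$, and \eqref{gradk} gives
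\[
\Big|\int\nabla h\cdot\nabla\rho\Big|\le2\int\omega\big(\lambda|\nabla\tg|+2\eta|Y|\big)|v||\nabla v|\les(\lambda\sigma+\eta)\D .\qedhere
\]
\end{proof}

\subsection{The time derivative}
Dots denote time derivatives. By \eqref{mass}, $\dot g=-\nabla\Gamma*j$, which lies in $C(I;L^2)$.

For $\psi\in C_c^\infty$ we have $\int\psi b=\int\rho(y)(\Lambda_{r(y)}*\psi)(y)\,dy$. The second factor is bounded and Lipschitz in $(t,y)$ on compact time intervals. So \eqref{mass} and \eqref{Lam} give
\begin{equation}\label{bdot}
|\dot b(z)|\les\int_{|z-y|\le r(y)}\frac{|j(y)|+\rho(y)|\dot r(y)|}{|z-y|^3}\,dy .
\end{equation}
Since $\dot r$ is bounded on compact time intervals, $\dot b\in L^\infty_{\rm loc}(I;L^2)$. Thus $t\mapsto h(t)-h(t_0)$ is locally Lipschitz in $L^2$, and
\[
\dot h=k(G_1\dot g+G_2f),\qquad\text{where }f:=\pa_t\tg=\dot g-\dot b .
\]

\begin{lem}\label{lem:time}
For almost every $t$, we have $-2\int\dot h\,\dot g\le C\eta\D$.
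\end{lem}

\begin{proof}
We have $G_2^2/G_1\le\eta b^{3/2}$, and $kG_1\gtrsim\eta w$ on $\{b\le1\}$. By Young's inequality,
\begin{equation}\label{young}
-2\int\dot h\,\dot g\le-c\eta\int_{\{b\le1\}}w\dot g^2+\eta\int wb^{3/2}f^2 .
\end{equation}

\emph{Step 1: the motion of the radius.} By \eqref{elldot} and the definition of $\mathcal S$,
\[
\dot r(x)^2\les\sum_{s\in2^{\mathbb Z}}\frac1{\sigma s^2}\int_{B(x,2s)}\one_{s\in\mathcal S(y)}|\nabla v(y)|^2dy .
\]
If $s\in\mathcal S(y)$, then $\rho(B(y,2s))\les\sigma s^2$ by \eqref{above}. Hence Fubini's theorem and Lemma \ref{lem:Q} give
\begin{equation}\label{rdot}
\int w\rho\,\dot r^2\les\int|\nabla v(y)|^2\sum_{s\in\mathcal S(y)}\sup\nolimits_{B(y,2s)}w\ dy\les\delta^{-1}\G .
\end{equation}

\emph{Step 2: a local bound for $f$.} Fix $x$ with $a=r(x)>0$, and put
\[
B_x=B(x,a),\qquad\mathcal J=a^{-3}\int_{5B_x}\big(|j|+\rho|\dot r|\big).
\]
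By \eqref{above2}, $\mathcal J^2\les\sigma\av{|\nabla v|^2+\rho\dot r^2}_{5B_x}$. By \eqref{bdot}, $\av{|\dot b|}_{2B_x}\les\mathcal J$. Testing \eqref{mass} against $\phi_{r(y)}(z-y)$ shows that $|\Delta f|=|\pa_t\trho|\les a^{-2}\mathcal J$ on $2B_x$. The interior estimate for Poisson's equation therefore gives
\[
\sup\nolimits_{B_x}|f|\les\av{|f|}_{2B_x}+\mathcal J .
\]
On $\{b\le1\}$ we write $f=\dot g-\dot b$. On $\{b>1\}$, which has relative measure $O(\sigma^{3/2})$ in $2B_x$, we use the Cauchy--Schwarz inequality. This yields
\begin{equation}\label{supf}
\sup\nolimits_{B_x}f^2\les\av{\dot g^2\one_{b\le1}+\sigma^{3/2}f^2}_{2B_x}+\sigma\av{|\nabla v|^2+\rho\dot r^2}_{5B_x}.
\end{equation}

\emph{Step 3: conclusion.} Let $F=\int_{\{r>0\}}w(x)\sup_{B_x}f^2\,dx$. We integrate \eqref{supf} against $w$, and use Lemma \ref{lem:pot}(3), \eqref{fub}, \eqref{gain} and \eqref{rdot}. The result is
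\[
F\les\int_{\{b\le1\}}w\dot g^2+\sigma^{3/2}\int_{\{r>0\}}wf^2+\sigma\delta^{-1}\G .
\]
The middle integral is finite and at most $F$, so that term can be absorbed. Since $b=0$ on $\{r=0\}$, \eqref{fub} and Lemma \ref{lem:pot}(2) give
\[
\eta\int wb^{3/2}f^2\les\eta\sigma^{3/2}F\les\eta\sigma^{3/2}\int_{\{b\le1\}}w\dot g^2+\eta\sigma^{5/2}\delta^{-1}\G .
\]
The first term is absorbed by the negative term in \eqref{young}. For the second, note that $\eta\sigma^{5/2}\delta^{-1}\le\sigma^{1/2}/\eta=\eta$.
\end{proof}

\subsection{The virial inequality}

\begin{prop}\label{prop:virial}
The function $P(t)=\int X\cdot j\,dx$ is locally absolutely continuous. For almost every $t$,
\begin{align}
P'&\le8\kappa^{-1}E(u)-(4-C\eta)\,\G+C\eta R^{-2}\|\rho\|_1,\label{P1}\\
P^2&\le\|\rho\|_1\|\rho+\rho_0\|_1\,\G .\label{P2}
\end{align}
\end{prop}

\begin{proof}
The fields $X$ and $\nabla X$ are bounded, and $\nabla\dv X=2\nabla h\in L^4$, locally uniformly in time. Also $\dot X=-2\nabla\Gamma*\dot h\in L^\infty_{\rm loc}(I;L^4)$. By \eqref{mom}, $j*\phi_\varepsilon\in C^1(I;L^1\cap L^\infty)$. So we may differentiate $\int X\cdot(j*\phi_\varepsilon)$ and let $\varepsilon\to0$ in the integrated identity. Since $\int\dot X\cdot j=-2\int\dot h\,\dot g$, we obtain
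\begin{align*}
P'={}&4\int|\nabla v|^2-4\G+2\int\nabla h\cdot\nabla\rho-2\int\dot h\,\dot g\\
&-\frac2\kappa\int h|u|^4+\frac{4p\nu}{\kappa(p+2)}\int h|u|^{p+2}.
\end{align*}
Using $h=1-k\le1$, $p<2$ and $\nu\ge0$, we get
\[
P'\le8\kappa^{-1}E(u)-4\G+2\kappa\int k\rho^2+2\int\nabla h\cdot\nabla\rho-2\int\dot h\,\dot g .
\]
Lemmas \ref{lem:space} and \ref{lem:time} now give \eqref{P1}. By the Cauchy--Schwarz inequality,
\begin{align*}
|P|&\le\frac1{2\pi^2}\iint|v(x)|\frac{|(x-y)\cdot\nabla v(x)|}{|x-y|^2}\mu(y)\,dx\,dy\\
&\le\frac1\pi\Big(\|\rho\|_1\|\mu\|_1\int Q(\nabla v,\nabla\bar v)\Big)^{1/2}.
\end{align*}
Together with \eqref{mumass}, this gives \eqref{P2}.
\end{proof}

\subsection{Lower bounds for $\G$}

\begin{lem}\label{lem:coer}
We have $\G\ge c(\eta)\,\Phi(\|\nabla u\|_2^2)$, where $c(\eta)>0$ depends only on $\eta$.
\end{lem}

\begin{proof}
By \eqref{b}, \eqref{Lam} and \eqref{above2}, for every $s>0$,
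\[
|\nabla b(x)|\les s\,\HL\rho(x)+s^{-1}\int_{|x-y|\le r(y)}\Gamma(x-y)\rho(y)\,dy
\les s\,\HL\rho(x)+\frac{b(x)+\sigma}s .
\]
Optimizing in $s$ gives $|Y|^2\les\HL\rho$. Also $k(1+\kappa b)^2\les w$. So \eqref{mu} and Lemma \ref{lem:pot}(1) yield
\[
\mu\les w\HL\rho+\HL\rho_0 .
\]
By H\"older's inequality and Lemma \ref{lem:pot}(3), $w\HL\rho\les\HL_{3/2}(w\rho)$. By \eqref{gain} and Lemma \ref{lem:V},
\[
\|w\rho\|_{L^{2,1}}\les\|\nabla(w^{1/2}v)\|_2^2\les\int w|\nabla v|^2+\lambda^2\sigma\int wV_+\rho\les_\eta\D .
\]
Since $\D\le\G+\sigma$, we conclude that $A:=\|\mu\|_{L^{2,1}}\les_\eta1+\G$.

Let $|\xi|=1$ and $0<\alpha<1$. The function $|z|^{-2}\one_{|z\cdot\xi|\le\alpha|z|}$ has $L^{2,\infty}$ norm $O(\alpha^{1/2})$. So \eqref{dX} gives
\[
Q(x)(\xi,\xi)\ge\alpha^2\big(h(x)-C\alpha^{1/2}A\big).
\]
Where $h\ge\frac12$, take $\alpha=c(1+A)^{-2}$. Elsewhere $k\ge\frac12$. Hence $k\,\Id+2Q\gtrsim(1+A)^{-4}\Id$ everywhere, and so $\|\nabla v\|_2^2\les_\eta\G(1+\G)^4$. This is the claim.
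\end{proof}

\begin{lem}\label{lem:core}
Let $\rho_0$ be given by \eqref{rho0}, with $R$ large in terms of $\eta$ and $M(u)$. Then $2Q\ge(\frac12-C\eta)\Id$ on $B(0,\eta R)$.
\end{lem}

\begin{proof}
Let $g_0=\Gamma*\rho_0$ and $\mu_0=\lambda\rho_0e^{-\lambda g_0}$. Since $\trho\ge\rho_0$ and $G\le\lambda g$, \eqref{mu} gives
\[
\mu\ge\lambda\rho_0k\ge\mu_0\,(1-\lambda\,\Gamma*\rho).
\]
By Newton's theorem, for $R<|y|<LR$,
\[
0\le g_0(y)-\frac\sigma2\log\frac{LR}{|y|}\le\frac\sigma4 .
\]
Integrating in polar coordinates and using $L^{-\lambda\sigma/2}=\eta$, we find
\[
1-2\eta\le\Gamma*\mu_0(0)\le1 .
\]
Let $Q_0$ be the matrix \eqref{dX} formed with $\mu_0$. As $\mu_0$ is radial, $Q_0(0)=\frac14\Gamma*\mu_0(0)\,\Id$. As $\mu_0$ vanishes on $B(0,R)$, we have $Q_0(x)=Q_0(0)+O(\eta)$ for $|x|\le\eta R$. For such $x$, the term $\lambda\mu_0\,\Gamma*\rho$ contributes at most
\[
CR^{-4}\int_{|y|<LR}\Gamma*\rho\les L^2R^{-2}\|\rho\|_1 ,
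\]
which is $O(\eta)$ for large $R$.
\end{proof}

\section{Blow up of $\K^-$}

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
Take $\rho_0=0$, and fix $\eta$ so that $C\eta\le1$ in \eqref{P1}. Then $\kappa$ is an absolute constant. Multiply \eqref{P1} by $\zeta^2$, integrate by parts and use \eqref{P2}:
\[
\int\zeta^2\big(3\G-8\kappa^{-1}E(u)\big)dt\le2\int\zeta\zeta'P\,dt
\le\int\zeta^2\G\,dt+\kappa^{-2}M(u)^2\int|\zeta'|^2dt .
\]
Lemma \ref{lem:coer} now gives \eqref{apriori}. For the last assertion, take $\zeta=1$ on $[0,T]$, with transitions at the two ends that do not depend on $T$. Then divide by $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tight}]
Let $\eta$ be small, to be fixed below, and let $\rho_0$ be given by \eqref{rho0}. We claim that, for $R$ large enough,
\begin{equation}\label{claim}
\kappa\,\G(t)\ge2m-C\eta\qquad\text{for all }t\in J .
\end{equation}
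By Lemma \ref{lem:coer}, there is $N=N(\eta)$, independent of $R$, such that \eqref{claim} holds whenever $\|\nabla u(t)\|_2>N$.

At the other times, put $u_R=\varphi(2x/(\eta R))\,u$. By \eqref{tight} and Lemma \ref{lem:var}, $\|u_R\|_4^4\ge4m-o(1)$ as $R\to\infty$, uniformly over these times. By \eqref{sob},
\[
\|\nabla u\|_{L^2(B(0,\eta R))}\ge\|\nabla u_R\|_2-\frac{CM(u)^{1/2}}{\eta R}\ge(4m)^{1/2}-o(1).
\]
Lemma \ref{lem:core} now gives \eqref{claim}.

We insert \eqref{claim} into \eqref{P1}, keeping $\eta\G$ aside. Since $\kappa\|\rho\|_1=M(u)$, we get for large $R$
\[
\kappa P'\le8\big(E(u)-m\big)+C\eta-\eta\kappa\G ,
\]
with $C$ absolute. Fix $\eta$ so that $C\eta\le m-E(u)$, and then fix $R$. By \eqref{P2}, there is $\gamma>0$ such that $P'\le-\gamma(1+P^2)$ almost everywhere on $J$. Thus $(\arctan P)'\le-\gamma$, and so $|J|\le\pi/\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
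(1) Put $E_0=\frac12\min\{m,\ c_0\Phi(4m)\}$. By Lemma \ref{lem:var}, $\|\nabla u(t)\|_2^2>4m$ on $I$. So the bracket in \eqref{apriori} is at least $2E_0-E(u)$, and this is $\gtrsim1+|E(u)|$ when $E(u)\le E_0$. Let $[t_1,t_2]\subset I$, and take $\zeta=\sin\frac{\pi(t-t_1)}{t_2-t_1}$ on this interval and $\zeta=0$ elsewhere. Then
\[
(t_2-t_1)^2\big(2E_0-E(u)\big)\le\pi^2C_0M(u)^2 ,
\]
which is the lifespan bound. By Lemma \ref{lem:var}, it applies to all nonzero data with $E(u_0)\le0$.

(2) If $u_0\circ A$ is a multiple of $u_0$, the factor has modulus one. By uniqueness, $|u(t)|$ is therefore $\mathfrak G$-invariant for all $t\in I$. Lemma \ref{lem:sym} and the conservation of mass give \eqref{tight} with $J=I$. Proposition \ref{prop:tight} then shows that $I$ is bounded.
\end{proof}

\end{document}
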